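# The moduli stack of stable surfaces is not proper over ℤ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct klt stable surfaces, over a 2-adic field and over $\overline{\mathbb F}_2((t))$, that have no limit in the moduli stack of stable surfaces after any base change. We also show that this obstruction is confined to the prime 2. In every odd residue characteristic, a locally stable family of surface pairs has $S_2$ special fibre, and in the boundary-free case it satisfies Kollár's condition. This extends results known for $p>5$ and answers a question of Kollár.

## 1. Introduction

A *stable surface* is a projective semi-log canonical (slc) surface with ample canonical class. A *KSB family* is a flat projective family of stable surfaces satisfying *Kollár's condition*: every reflexive power $\omega^{[m]}$ is flat and commutes with base change. Let $\overline{\mathcal M}_{2,v}$ be the stack of KSB families with $K^2=v$.

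**Previous results.**

- The stack is proper in characteristic 0 ([KSB], [Ale]; see [K23a]).
- Over $\mathbb Z[1/30]$ it is separated and of finite type ([Pat], [BMP+]). Arvidsson, Bernasconi and Patakfalvi [ABP] proved that it is proper there, assuming locally stable reduction. Their main step is a depth theorem for locally stable families in residue characteristic $p>5$. It rests on the minimal model program and on vanishing theorems [BK] that fail for $p\le5$.
- In small characteristic, depth results were known under $F$-regularity or $F$-purity hypotheses ([Das], [MSTWW], [PST]).
- For stable pairs of dimension at least 3, properness fails in positive characteristic (Kollár [K23b], Posva [Pos]).

Properness of $\overline{\mathcal M}_{2,v}$ over $\mathbb Z$, the analogue of the Deligne–Mumford theorem, remained open. Posva [Pos, §1.1] asks whether there are pathological families of surfaces for $p\le5$. Kollár [K23b, Question 7] asks whether a Cartier divisor in the boundary of an slc threefold is weakly normal.

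**Theorem A.** *Let $k=\overline{\mathbb F}_2$, and let $V$ be $W(k)$ or $k[[t]]$. For infinitely many $v$ there is a flat projective family of surfaces $X\to\operatorname{Spec}V$, with $4K_X$ Cartier and ample, such that:*

1. *the geometric generic fibre is klt with $K^2=v$, and $2K$ is not Cartier on it;*
2. *the special fibre is normal and log canonical, and $2K$ is Cartier on it;*
3. *the generic fibre does not extend to a KSB family over any DVR dominating $V$.*

*Hence $\overline{\mathcal M}_{2,v}$ is not proper over $\mathbb Z$ for infinitely many $v$, and likewise over $\mathbb F_2$.*

**Theorem B.** *Let $V$ be an excellent DVR with perfect residue field of characteristic $p\ge3$. Let $X$ be flat and of finite type over $V$, of pure relative dimension 2, with special fibre $X_0$. Let $\Delta$ be an effective $\mathbb Q$-divisor such that $(X,X_0+\Delta)$ is slc. Then:*

1. *$X_0$ is $S_2$, so $(X_0,\Delta|_{X_0})$ is slc;*
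2. *if $\Delta=0$, every $\omega_{X/V}^{[m]}$ commutes with base change.*

The cases $p=3,5$ are new. Part (2) is false for $p=2$ by Theorem A.

Applying (1) to a local equation of $S$ answers Kollár's question. *If $(X,S+\Delta)$ is an slc threefold over a perfect field of odd characteristic and $S$ is Cartier, then $S$ is demi-normal, hence weakly normal.* In characteristic 2, the pinch point $x^2=y^2z$ in $\mathbb A^3$ already fails to be weakly normal.

We do not prove locally stable reduction, so properness over $\mathbb Z[1/2]$ remains open. For $p=2$ we do not decide Theorem B(1), nor properness of the closure of the locus of smooth surfaces.

**Method.** The starting point is Kollár's paper [K18], which controls pluricanonical sheaves on slc surfaces through the Poincaré residue. Along a boundary curve $D$, a point is either plt, and then the residue map is surjective in every degree, or an lc centre, and then $2(K+D)$ is Cartier.

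For Theorem A, this dichotomy computes the index of a wild quotient from a different. For Theorem B, we use the surjectivity to glue Frobenius splittings and to compute the Cartier operator on a curve. To pass from the fibre to the total space we kill local cohomology in a finite cover, an idea used for adjunction in [MSTWW]. Theorem B uses no threefold minimal model program.

## 2. Quoted results

**(Q1) Log canonical surface germs over an algebraically closed field** ([K13, §3.3], [K18, Reminder 9]).

(a) Let $(T,D)$ be lc with $D\ne0$ reduced. There are two cases.

- The pair is plt. Then $D$ is smooth and its different has coefficient $1-1/r$. The germ is smooth if $r=1$ and of type $A_1$ if $r=2$.
- The point is an lc centre. Then $D$ is smooth or nodal, the different has coefficient 1 on each branch, and $2(K_T+D)$ is Cartier.

(b) A normal lc germ is of one of two kinds.

- It is *star-shaped*. The minimal resolution has a smooth central curve $E$, with chains of determinants $r_1,\dots,r_n\ge2$ attached. Either $E$ is elliptic and $n=0$, or $E\cong\mathbb P^1$ and $\sum(1-1/r_i)\le2$. We include smooth points by blowing up once.
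- It is a cusp or has graph $\tilde D_n$ with $n\ge5$. Then $2K$ is Cartier, and two curves of discrepancy $-1$ meet transversally on some resolution.

Non-Gorenstein lc germs are rational. On a resolution of a rational singularity, numerically trivial line bundles are trivial.

**(Q2) Surfaces.** Let $\tilde T\to T$ be a resolution of a normal affine surface. Let $L$ be a relatively nef $\mathbb Q$-divisor with exceptional fractional part. Then $H^1(\tilde T,K_{\tilde T}+\lceil L\rceil)=0$ [K13, 10.4]. Also, a normal surface pair $(T,D)$, with $D$ reduced and $K_T+D$ $\mathbb Q$-Cartier, is lc near $D$ if its different has coefficients at most 1 [Tan, Theorem 5.1].

**(Q3) Dlt modifications** [K21, Theorem 9, Corollary 10]. Let $(X,\Delta)$ be a normal excellent threefold pair with a dualizing complex, where $\Delta$ is a boundary and $K_X+\Delta$ is $\mathbb Q$-Cartier. There is a proper birational $g:X'\to X$, with reduced exceptional divisor $E$, such that $(X',g_*^{-1}\Delta+E)$ is dlt and $K_{X'}+g_*^{-1}\Delta+E$ is $g$-nef. There is no restriction on the characteristic.

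**(Q4) Finite covers** ([HH], [Bh, Theorem 5.1]). Let $(R,\mathfrak m)$ be a complete normal local domain of dimension 3 and positive residue characteristic, with absolute integral closure $R^+$. Then $H^2_{\mathfrak m}(R^+)=0$.

**(Q5) Simultaneous resolution** [Art74, Theorem 3]. The versal deformation of a rational surface singularity over the Witt ring has an irreducible component that admits a simultaneous minimal resolution after a finite surjective base change. A rational triple point is Cohen–Macaulay of codimension 2, hence unobstructed, so for it this component is everything.

## 3. Proof of Theorem A

### Step 1. Construction

We use a smooth projective curve $C/V$ with an involution $\tau$ and two fixed sections $P_1,P_2$.

- If $V=W(k)$, take $C=\mathbb P^1$, $\tau(u)=1/u$, and the sections $u=\pm1$.
- If $V=k[[t]]$, take the elliptic curve $w^2+t^2uw+w=u^3$ with $\tau=-1$. Let $P_1$ be the origin and $P_2=(t^{-2},t^{-3})$.

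In both cases, the fixed points of $\tau$ are exactly the points of $P_1\cup P_2$. The two sections are distinct and meet in the special fibre.

Put $f=ab(a^2+ab+b^2)$. Its zero scheme $\Phi\subset\mathbb P^1_V$ consists of four disjoint sections. The involution $\iota:(a:b)\mapsto(b:a)$ permutes them freely, since $f(1,\pm1)$ is a unit.

Let $Y$ be the relative Proj over $C$ of the graded algebra generated by $\mathcal O_C[a,b]$ and $f\cdot\mathcal O_C(P_1+P_2)$. If $g$ is a local equation of $P_1+P_2$, then locally
$$Y=\{gz=f(a,b)\}\subset C\times\mathbb P(1,1,4).$$
The maps $\tau$ and $\iota$ induce an involution $\sigma$ of $Y$.

Outside the two sections $\Sigma=\{a=b=g=0\}$, the scheme $Y$ is smooth over $V$. Moreover, $\sigma$ acts freely there: a fixed point would have $g=0$ and $a=\pm b\neq0$, contradicting $f=gz=0$.

Near $\Sigma$, the scheme $Y$ is the Cartier divisor $g=f$ in $C\times\operatorname{Spec}V[a,b]^{(4)}$, where the superscript denotes the Veronese subring. So the fibres of $Y$ are normal and $2K_Y$ is Cartier.

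Let $X=Y/\sigma$. It is normal, flat and projective over $V$, and smooth outside the image of $\Sigma$. Taking norms shows that $4K_X$ is Cartier. We make $K_X$ ample in Step 4.

### Step 2. The special fibre is $Y_0/\sigma$

We must show that invariant functions on $Y_0$ lift to invariant functions near $\Sigma$. Let $A$ be the local ring of $C$ at $P_1\cap P_2$, and let $B=A[a,b]^{(4)}/(f-g)$ be the chart $z\ne0$.

Filter $B$ by degree. The graded pieces of $B/A$ are $A\otimes H^0(\Phi,\mathcal O(4j))$ for $j\ge1$. They are $V$-flat, and they are induced $\langle\sigma\rangle$-modules because $\iota$ acts freely on $\Phi$. So every invariant of $(B/A)\otimes k$ is a trace.

Thus an invariant of $B\otimes k$ is the sum of a trace and an invariant of $A\otimes k$. Traces lift. Invariants of $A\otimes k$ lift because $C/\tau=\mathbb P^1_V$ has special fibre $C_0/\tau$. Hence $X_0=Y_0/\sigma$, which is normal.

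### Step 3. The singularities

Let $X_*=Y_*/\sigma$ be a geometric fibre. Work over a zero of $g$ of multiplicity $n$. Thus $n=1$ on the generic fibre and $n=2$ on the special fibre.

Pulling back the minimal resolution of the cone gives $\mu:Z\to Y_*$, with local equation $y^n=e\,f(a,b)$. Here $y$ is a parameter on the curve and $e$ is a fibre coordinate of $\mathcal O_{\mathbb P^1}(-4)$. The exceptional curve is $E=\{y=e=0\}\cong\mathbb P^1$. The surface $Z$ is smooth if $n=1$ and has four $A_1$ points if $n=2$. By adjunction,
$$K_Z+\tfrac n2E=\mu^*K_{Y_*},\qquad \operatorname{Diff}_E=(1-\tfrac1n)\Phi .$$

Let $Z'=Z/\sigma$, let $E'$ be the image of $E$, and let $\mu':Z'\to X_*$ be the induced map. The quotient map is étale in codimension 1, so
$$K_{Z'}+\tfrac n2E'=\mu'^*K_{X_*}.\tag{1}$$

The curve $E'$ is unibranch. Its normalization is $E/\iota$, with coordinate $a/b+b/a$. By the Hurwitz formula, the pull-back of $\operatorname{Diff}_{E'}$ is $\operatorname{Diff}_E$ plus the ramification divisor. The latter is $\{a^2=b^2\}$ in every characteristic. Therefore
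$$\operatorname{Diff}_{E'}=\tfrac12[2]+\tfrac12[-2]+(1-\tfrac1n)\bigl([-1]+[\infty]\bigr).$$
In characteristic 2 the first two terms add up to $[0]$. In all cases the nonzero coefficients are $\frac12$ or 1. By (Q2) and (Q1a), the pair $(Z',E')$ is lc and $2(K_{Z'}+E')$ is Cartier.

*The special fibre.* Here $n=2$, so (1) shows that $X_0$ is lc. The $A_1$ points of $Z'$ give divisors of discrepancy $-\frac12$. So the singularity is not Gorenstein, and hence it is rational. The Cartier divisor $2(K_{Z'}+E')$ is numerically $\mu'$-trivial, so it descends. Thus $2K_{X_0}$ is Cartier.

*The generic fibre.* Here $n=1$, so (1) shows that $X_*$ is klt. Suppose $2K_{X_*}$ were Cartier. Then $2K_{Z'}+E'$ would be Cartier, and hence so would $E'$. But $E'$ is smooth, being unibranch and at worst nodal. Then $Z'$ would be smooth along $E'$ and $\operatorname{Diff}_{E'}$ would vanish, a contradiction.

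*Remark.* Over $W(k)$ the mechanism is visible directly. With $g=u-u^{-1}$, the local generator $\bigl(da\wedge db\wedge d\log u/d(g-f)\bigr)^{2}$ of $\omega_Y^{[2]}$ is $\sigma$-anti-invariant. It becomes invariant modulo 2.

### Step 4. Ampleness

Let $H$ be very ample on $X$, and let $N\gg0$. By Bertini's theorem, choose a divisor in $|3NH|$ whose special fibre is smooth and avoids the singular point of $X_0$. It is smooth over $V$ and disjoint from the image of $\Sigma$.

Replace $X$ by the cyclic triple cover branched along this divisor. The cover is étale over the singular points and smooth over $V$ elsewhere. Its canonical class is the pull-back of $K_X+2NH$, which is ample, with volume tending to infinity with $N$. This proves parts (1) and (2).

### Step 5. There is no other limit

**Lemma 1.** *Let $X$ be normal, flat and projective of relative dimension 2 over a complete DVR. If $K_X$ is $\mathbb Q$-Cartier and $X_0$ is slc, then $(X,X_0)$ is lc.*

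*Proof.* This is the standard argument. Apply (Q3) to $(X,X_0)$, and let $T$ be the strict transform of $X_0$. Put
$$B=g^*(K_X+X_0)-(K_{X'}+T+E).$$
By the negativity lemma, $B$ is effective and its support is a union of fibres of $g$.

If $B\neq0$, then $B$ meets $T$ by properness. It does so along a curve, since it is $\mathbb Q$-Cartier. At the generic point of that curve the dlt pair has two boundary components, so it is snc there. By adjunction, the curve has discrepancy less than $-1$ over the normalization of $X_0$ with its conductor. This contradicts the slc hypothesis. ∎

Suppose a KSB family $X'$ over a DVR $V'\supset V$ extends the generic fibre of $X$. We may take $V'$ complete with algebraically closed residue field.

Both $X'$ and $X_{V'}$ are normal, having normal generic fibre and reduced special fibre. Lemma 1 applies to both. Let $\Gamma$ be the normalized graph of the birational map between them. For divisible $m$, the $m$-canonical sections of either model are then the sections of $m(K_\Gamma+(\Gamma_0)_{\rm red})$. Both canonical classes are ample, so $X'\cong X_{V'}$.

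Thus $\omega^{[2]}_{X'_0}$ is invertible. By Kollár's condition, $\omega^{[2]}_{X'/V'}$ is invertible too, contradicting part (1). So the valuative criterion of properness fails. ∎

## 4. From the total space to the fibre

From now on $p\ge3$, and we are in the setting of Theorem B.

By adjunction and the classification of lc germs in codimension 2 [K13, 2.31, 4.8], the fibre $X_0$ is reduced and has at worst nodes in codimension 1. These nodes do not lie in $\operatorname{Supp}\Delta$, and the $S_2$-hull of $X_0$ with the restriction of $\Delta$ is slc. We use only these facts, the $S_2$ property of $X$, and the $\mathbb Q$-Cartier property of $K_X+\Delta$.

We may therefore assume that $V$ is complete, with uniformizer $t$ and algebraically closed residue field $k$. We replace $X$ by the spectrum of its completed local ring $R$ at a closed point $o\in X_0$.

Put $U=X\setminus\{o\}$ and $U_0=X_0\setminus\{o\}$. Then $X$ is Gorenstein along $U_0$, and $U_0$ is connected by Grothendieck's connectedness theorem. So the $S_2$-hull $S$ of $X_0$ is local. We use the following notation:

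- $\mathfrak n$ is the maximal ideal of $\mathcal O_S$, and $\Delta_S=\Delta|_S$;
- $M_m=\omega_S^{[m]}$;
- $I_m\subset M_m$ is the image of $\omega_X^{[m]}$, and $\ell_m$ is its colength;
- $W_m$ is the image of $H^2_o(\omega_X^{[m]})\to H^2_o(M_m)$.

We must show that $\ell_0=0$, and that all $\ell_m$ vanish if $\Delta=0$.

**Lemma 2.** *We have $\ell_m=\ell_{1-m}$. If $s\in M_m$ and $sW_{1-m}=0$ in $H^2_o(M_1)$, then $s\in I_m$.*

*Proof.* The module $H=H^2_o(\omega_X^{[1-m]})$ has finite length, since $\omega_X^{[1-m]}$ is Cohen–Macaulay on $U$. Multiplication by $t$ on $H$ has kernel $M_{1-m}/I_{1-m}$ and cokernel $W_{1-m}$. So these two modules have equal length.

The Matlis dual of
$$0\to W_{1-m}\to H^2_o(M_{1-m})\to H^3_o(\omega_X^{[1-m]})\xrightarrow{t}H^3_o(\omega_X^{[1-m]})\to0$$
is
$$0\to\omega_X^{[m]}\xrightarrow{t}\omega_X^{[m]}\to M_m\to W_{1-m}^\vee\to0 .$$
The last map is given by multiplication into $H^2_o(M_1)$ followed by the trace. Both claims follow. ∎

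Let $F$ denote Frobenius, and let $\kappa:M_{1+pn}\to M_{1+n}$ be the Cartier operator, so that $\kappa(u^p\eta)=u\,\kappa(\eta)$. Call $m$ *admissible* if $\Delta=0$ or $m=1$.

**Proposition 3.** *There are an integer $c$ and, for each admissible $m$, an $\mathcal O_S$-submodule $J_m\subset M_m$ such that*
$$\mathfrak n^cM_m\subset J_m\subset I_m,\qquad \kappa(J_{1+p(m-1)})\subset J_m .$$

*Proof.* Put $n=1-m$. We construct submodules $N_n\subset H^2_o(M_n)$ with
$$W_n\subset N_n,\qquad \mathfrak n^cN_n=0,\qquad F(N_n)\subset N_{pn}.$$
Then $J_m=\{s:sN_{1-m}=0\}$ works, by Lemma 2 and the formula $\kappa(s)\xi=\kappa(sF\xi)$.

*The cover.* If $\Delta=0$, choose $r>0$ and a generator $\epsilon$ of $\omega_X^{[r]}$. Choose a finite surjection $\pi:Y\to X$, with $Y$ normal of pure dimension 3, on which $\epsilon$ has an $r$-th root $\theta$. Division by $\theta^n$ gives maps $\omega_X^{[n]}\to\pi_*\mathcal O_Y$. If $\Delta\ne0$, only $n=0$ occurs, and we read $\epsilon^n=\theta^n=1$ and $r=1$ below.

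The modules $H^2_o(\omega_X^{[n]})$ have finite length and are periodic in $n$. By (Q4), we can enlarge $Y$ so that they all map to zero in $H^2_o(\pi_*\mathcal O_Y)$.

*Definition of $N_n$.* Let $S'$ be the normalization of $(Y_0)_{\rm red}$. It maps onto the normalization $\bar S$ of $S$. On $U_0$, put $Q_n=M_n\otimes(\mathcal O_{S'}/\mathcal O_S)$.

For each node $\gamma\in U_0$, fix an algebraic closure $\Omega$ of $k(\gamma)$. Since $p\ne2$, there are two $\Omega$-points of $\bar S$ over $\gamma$. Lift them to $\Omega$-points $y_1,y_2$ of $S'$, and define
$$\delta_\gamma:H^0(U_0,Q_n)\to M_n\otimes\Omega,\qquad \beta\mapsto\beta(y_1)-\beta(y_2).$$
Let $B_n$ be the submodule of those $\beta$ for which $\delta_\gamma(\beta)^r/\epsilon^n\in\Omega$ is integral over $R$ for every $\gamma$. Let $N_n$ be the image of $B_n$ in $H^1(U_0,M_n)=H^2_o(M_n)$. Clearly $F(N_n)\subset N_{pn}$.

*Finite length.* The torsion subsheaf of $Q_n$ is $M_n\otimes(\mathcal O_{\bar S}/\mathcal O_S)$, and the $\delta_\gamma$ are jointly injective on it. So $B_n$ embeds in
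$$H^0(U_0,Q_n/\text{torsion})\oplus\bigoplus_\gamma\delta_\gamma(B_n).$$
The first summand is finitely generated, because a torsion-free sheaf on $U_0$ embeds in a free one. The others are finitely generated by finiteness of the integral closure of $R$ in a finite extension of $k(\gamma)$. Hence $N_n$ has finite length. By periodicity, one $c$ works for all $n$.

*The inclusion $W_n\subset N_n$.* Represent a class in $H^1(U,\omega_X^{[n]})$ by a Čech cocycle $(\xi_{ij})$. By the choice of $Y$, we have $\xi_{ij}=(u_i-u_j)\theta^n$ for regular functions $u_i$ on the preimages of the charts. The sections $u_i\theta^n$ define $\beta\in H^0(U_0,Q_n)$, whose boundary is the restricted class. We must show that $\beta\in B_n$.

We claim that the point $(y_1,y_2)$ of $Y\times_XY$ lies on an integral closed subscheme $\Gamma$ of dimension at least 2. The strict henselization of $X$ at $\gamma$ is Cohen–Macaulay of dimension 2. It has at most two components, since its special fibre is a node. So any two of its components share a curve. The strict henselizations of $Y$ at $y_1$ and $y_2$ each surject onto a component. Their fibre product, which is local, therefore has positive dimension. As the closure of $(y_1,y_2)$ has dimension 1, the claim follows.

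On $\Gamma$, the two pull-backs of $\theta^n$ differ by a root of unity $\zeta$. The functions $\mathrm{pr}_1^*u_i-\zeta\,\mathrm{pr}_2^*u_i$ glue on the punctured spectrum of the normalization of $\Gamma$. Since $\dim\Gamma\ge2$, the resulting function extends across the closed point, so it is integral over $R$. Its value at $(y_1,y_2)$ is $\delta_\gamma(\beta)/\theta(y_1)^n$. Hence $\beta\in B_n$. ∎

## 5. Residues and the Cartier operator

We now show that the modules $J_m$ are large. The tool is the following characteristic-free form of Kollár's surjectivity statement [K18, Proposition 11].

**Lemma 4.** *Let $Z\to T$ be a proper birational morphism of normal surfaces, with $T$ affine. Let $(Z,E)$ be plt with $E$ prime. Let $L$ be a relatively nef Weil divisor not containing $E$. Then the residue map*
$$H^0(Z,K_Z+E+L)\to H^0(E,K_E+\lceil L|_E\rceil)$$
*is surjective.*

*Proof.* Let $g:\tilde Z\to Z$ be the minimal resolution, and let $\tilde E$ be the strict transform of $E$. The exceptional discrepancies exceed $-1$, so the source equals $H^0(\tilde Z,K_{\tilde Z}+\tilde E+\lceil g^*L\rceil)$. The curve $\tilde E$ meets the exceptional locus transversally, so $\lceil g^*L\rceil|_{\tilde E}=\lceil L|_E\rceil$. Now apply the vanishing in (Q2). ∎

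Call $s\in M_m$ a *generator* if $M_m=\mathcal O_Ss$. Write $q=p^e$.

**Proposition 5.** *Suppose that $S$ is non-normal, or normal but not star-shaped. If $\Delta=0$, then $J_m$ contains every non-generator of $M_m$. If $\Delta\ne0$, then $J_1=M_1$.*

*Proof.* We first find $\psi\in M_{-2}$ such that $u_e=\kappa^e(\psi^{(q-1)/2})\in\mathcal O_S$ is a unit for all $e$.

If $S$ is normal, take a generator of $M_{-2}$. At a crossing of two curves of discrepancy $-1$, it is a unit times $(dx\wedge dy/xy)^{-2}$. So $u_e$ does not vanish there.

If $S$ is not normal, we follow the gluing in [K18, Theorem 8]. Let $(S_i,D_i)$ be the components of $\bar S$ with their conductors. They are lc, and $D_i\ne0$. Choose parameters $z$ on the branches of the $D_i$ so that the gluing involution either interchanges two of them or acts by $z\mapsto-z$. Then $(dz/z)^{-2}$ is invariant. It lifts to a section of $-2(K_{S_i}+D_i)$ on each component:

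- At an lc centre, this divisor is Cartier, and $(dz/z)^{-2}$ generates its restriction to $D_i$.
- At a plt point with different $d<1$, Lemma 4 shows that the residues fill out $\omega_{D_i}^{-2}(\lceil-3d\rceil\cdot[0])$. This contains $(dz/z)^{-2}$.

The lifts descend to a section $\psi\in M_{-2}$ by [K13, 5.8]. The Cartier operator commutes with residues and fixes $dz/z$, so $u_e$ is a unit.

For $s\in M_m$ we now have
$$u_es=\kappa^e\bigl(s^q\psi^{(q-1)/2}\bigr).$$
So $s\in J_m$ as soon as $s^q\psi^{(q-1)/2}\in\mathfrak n^cM_{1+q(m-1)}$ for some $e$.

If $\Delta=0$ and $s$ is not a generator, then $s^r\in\mathfrak nM_{rm}$. So this condition holds for large $e$.

If $\Delta\neq0$, then $S$ is not normal, since otherwise it would be klt and hence star-shaped. A component $(S_i,D_i)$ containing a component of $\Delta_S$ is plt. There the residue of any $s\in M_1$ is regular, so $s^2\psi\in\mathfrak n$. The condition then holds for large $e$, because $s^q\psi^{(q-1)/2}=s(s^2\psi)^{(q-1)/2}$. ∎

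Call $S$ *special* if its minimal resolution consists of a chain $C_1,\dots,C_5$ of $(-2)$-curves and a $(-3)$-curve $C_0$ meeting $C_3$. This is a rational triple point.

**Proposition 6.** *Suppose that $S$ is star-shaped.*

1. *If $S$ is not special, then $J_m$ contains every non-generator, for all admissible $m$.*
2. *If $S$ is special, then $\Delta=0$, $J_0\supset\mathfrak n$ and $J_2=M_2$.*
3. *If $\Delta\ne0$ and $J_1\ne M_1$, then either $p=3$ and $S$ is of type $E_6$, $E_7$ or $E_8$, or $p=5$ and $S$ is of type $E_8$.*

*Proof.* Let $\mu:Z\to S$ extract only the central curve $E$. Then $(Z,E)$ is plt, with different $\sum(1-1/r_i)P_i$. Let $a\ge0$ be the log discrepancy of $E$ over $S$.

Write $d=-E^2=b-\sum c_i/r_i$. Here $-b$ is the self-intersection of the central curve on the resolution, and $0<c_i<r_i$ is prime to $r_i$.

For $0\ne s\in M_m$, let $v(s)$ be the coefficient of $E$ in $\mu^*\operatorname{div}(s)$. It is nonnegative and vanishes exactly for generators. It is an integer if $a=0$. Its values have bounded denominators.

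Sections with large $v$ lie in $\mathfrak n^cM_m\subset J_m$, uniformly in $m$, by Chevalley's lemma and periodicity. So, unless there is nothing to prove, we can choose $s\in M_m\setminus J_m$ with $v(s)$ maximal over all admissible $m$.

If $v(s)+a=0$, then all non-generators lie in the $J_m$ and $\Delta=0$, so we are done. Assume that $v(s)+a>0$.

*Reduction to $E$.* Write $s=\eta\otimes u$, where $\eta$ is a rational 2-form with a simple pole along $E$. Let $L$ be the strict transform of $\operatorname{div}(u)$. Then
$$\eta\in H^0(Z,K_Z+E+L),\qquad L\equiv-(v(s)+a)E .$$
In particular, $A=L|_E$ has positive degree.

We claim that the residue of $\eta$ is not in the image of
$$\kappa:H^0(E,K_E+\lceil pA\rceil)\to H^0(E,K_E+\lceil A\rceil).$$
Otherwise, by Lemma 4, lift a preimage to $\eta'\in H^0(Z,K_Z+E+pL)$ and put $s'=\eta'\otimes u^p$. Then $v(s')+a=p(v(s)+a)$, so $v(s')>v(s)$. Also $s-\kappa(s')$ is zero or has larger $v$ than $s$, since $\eta-\kappa(\eta')$ has no pole along $E$. By maximality, both $\kappa(s')$ and $s-\kappa(s')$ lie in $J_m$. This contradicts $s\notin J_m$.

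Dually, Frobenius $H^1(E,-\lceil A\rceil)\to H^1(E,-\lceil pA\rceil)$ is not injective. Let $P$ be the reduced support of the fractional part of $A$. Following Tango and Hara (cf. [Ha]), consider the exact sequence
$$0\to\mathcal O_E(-\lceil A\rceil)\to F_*\mathcal O_E(-\lceil pA\rceil)\xrightarrow{\rm d}F_*\omega_E(P-\lceil pA\rceil).$$
The last sheaf must have a nonzero section. Hence
$$0<\deg\lceil pA\rceil\le\deg K_E+\deg P.\tag{2}$$

*Numerical analysis.* Inequality (2) excludes elliptic $E$, and it excludes $\deg P\le2$. It also excludes type $(2,2,2,2)$, where $\deg\lceil pA\rceil>\frac12\deg P$ because $p$ is odd.

So there are three arms, the fractional parts $\alpha_i\in\frac1{r_i}\mathbb Z$ of $A$ at the $P_i$ are nonzero, and $\deg\lceil pA\rceil=1$. Since $\eta$ has nonzero residue, $\deg\lceil A\rceil\ge2$. These conditions force $\deg\lfloor A\rfloor=-1$. Therefore
$$\sum\lceil p\alpha_i\rceil=p+1,\qquad 0<\sum\alpha_i-1\le\frac1p,\qquad d\,v(s)=\sum\Bigl(\alpha_i-\frac1{r_i}\Bigr).\tag{3}$$
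The last equation computes the degree of $K_Z+E+L$ on $E$. The first excludes type $(2,2,r)$. The remaining types are $(2,3,r)$ with $3\le r\le6$, $(2,4,4)$ and $(3,3,3)$.

Suppose $v(s)=0$. Then all non-generators lie in the $J_m$. Moreover $\alpha_i=1/r_i$, so $\sum1/r_i>1$. If $p$ divided no $r_i$, we would have $\lceil p/r_i\rceil\ge(p+1)/r_i$ for all $i$, contradicting (3). So either $p=3$, or $p=5$ and the type is $(2,3,5)$. If $m=1$, then $S$ is also Gorenstein, hence of type $E_n$.

Suppose $v(s)>0$, so that some $\alpha_i\ge2/r_i$. Use the inequality in (3) if $p\ge5$, and the first equation if $p=3$. Up to order, only two possibilities remain:

- type $(2,3,6)$ with $\alpha=(\frac12,\frac13,\frac13)$;
- type $(3,3,3)$ with $\alpha=(\frac13,\frac13,\frac23)$.

In both, $a=0$. So $\Delta=0$, which completes the proof of part (3), and $v(s)$ is an integer.

In the first case, $d\in\frac13\mathbb Z$ but $d\,v(s)=\frac16$, which is impossible. In the second, $d=\frac13$ and $v(s)=1$. Since $b\ge2$, this gives $b=2$ and $(c_i)=(2,2,1)$. So $S$ is special. This proves (1).

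Finally, let $S$ be special. Then $a=0$, so $\Delta=0$. We have shown that all sections with $v>1$ lie in the $J_m$. A section of $M_m$ with $v=1$ would cut out on $E$ an effective $\mathbb Q$-divisor of degree $\frac13$, with fractional parts $\{(2m-c_i)/3\}$. For $m=0$ and $m=2$ these add up to $\frac43$, so there is no such section. Also $M_2$ has no generator, because $S$ has index 3. This proves (2). ∎

## 6. Proof of Theorem B

### The case $\Delta=0$

By Propositions 5 and 6, $I_0\supset\mathfrak n$. Since $1\in I_0$, we get $\ell_0=0$. So $X_0=S$ and $X$ is Cohen–Macaulay. If $S$ is Gorenstein, then so is $X$, and we are done.

Suppose $S$ is neither Gorenstein nor special. For each $m$, at least one of $M_m$ and $M_{1-m}$ has no generator. So one of $\ell_m,\ell_{1-m}$ is zero, and by Lemma 2 both are.

Suppose $S$ is special. Then $\ell_0=\ell_1=\ell_2=0$, so it suffices to show that $3K_X$ is Cartier. This can be checked after a finite extension of $V$. By (Q5), we may thus assume there is a simultaneous minimal resolution $\rho:\tilde X\to X$, with special fibre $\tilde S$, whose generic exceptional curves are geometrically integral.

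Let $\mathcal E_i$ be the closures of these curves, and put $Z_i=\mathcal E_i|_{\tilde S}$. The $Z_i$ are effective exceptional cycles. They are linearly independent, since their intersection matrix is negative definite.

Write $\rho^*K_X=K_{\tilde X}+\sum a_i\mathcal E_i$, with $a_i\ge0$. Restricting to $\tilde S$ gives
$$\sum3a_iZ_i=2C_0+C_1+2C_2+3C_3+2C_4+C_5.\tag{4}$$
Let $b_i=K_{\tilde S}\cdot Z_i$, which is the coefficient of $C_0$ in $Z_i$. Then $\sum a_ib_i=\frac23$.

Adjunction on the generic fibre gives $Z_i^2\ge-b_i-2$, and hence $a_i\ge b_i/(b_i+2)$. So $b_i\le1$ for all $i$. Moreover, either exactly one index has $b_i=1$, with $a_i=\frac23$, or exactly two do, each with $a_i=\frac13$. In either case, $3a_i\in\mathbb Z$ when $b_i=1$.

The $Z_i$ with $b_i=0$ are linearly independent roots of the lattice $A_5$ spanned by $C_1,\dots,C_5$. Independent roots of $A_5$ span a primitive sublattice, since they are the edge vectors of a forest. So (4) gives $3a_i\in\mathbb Z$ for all $i$.

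Thus $3\rho^*K_X$ is a line bundle, and it is trivial on $\tilde S$. Since $H^1(\tilde S,\mathcal O)=0$, a trivializing section lifts to $\tilde X$. Hence $I_3$ contains a generator, and $3K_X$ is Cartier.

In all cases the sheaves $\omega_X^{[m]}$ are flat with $S_2$ fibres, so they commute with base change.

### The case $\Delta\ne0$

If $J_1=M_1$, then $\ell_0=\ell_1=0$. By Propositions 5 and 6, only the double points of Proposition 6(3) remain. Identify $M_1$ with $\mathcal O_S$. We show that $\mathfrak nW_1=0$. Lemma 2 then gives $I_0\supset\mathfrak n$, and hence $\ell_0=0$.

By Artin's normal forms [Art77], $S$ is given by $z^2+\varphi(x,y)$ plus terms in $x,y$ of higher weight:

| type | $\varphi$ | weights of $x,y,z$ |
|---|---|---|
| $E_6$ | $x^3+y^4$ | $4,3,6$ |
| $E_7$ | $x^3+xy^3$ | $6,4,9$ |
| $E_8$ | $x^3+y^5$ | $10,6,15$ |

The weights define a divisorial valuation $v$ of log discrepancy 1. Its graded ring is $G=k[x,y,z]/(z^2+\varphi)$.

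Let $\epsilon$ generate the Cartier divisor $r(K_X+\Delta)$, for some $r>0$. It restricts to $1/g$ on $S$, where $\operatorname{div}(g)=r\Delta_S$. Since $(S,\Delta_S)$ is lc, we have $v(g)\le r$.

Choose a finite normal cover $Y$ of $X$ carrying $\epsilon^{1/r}$. Division by $\epsilon^{1/r}$ maps $\omega_X$ to $\mathcal O_Y$. By (Q4), we may assume that this map kills $H^2_o(\omega_X)$. So every $\xi\in W_1$ satisfies $g^{1/r}\xi=0$ on the normalization $S'$ of a component of $Y_0$.

Apply $F^e$, and then an $\mathcal O_S$-linear map $\mathcal O_{S'}\to\mathcal O_S$ sending 1 to some $h\ne0$. With $h_e=h\,g^{\lceil q/r\rceil}$, we obtain
$$h_eF^e\xi=0,\qquad v(h_e)\le q+O(1).\tag{5}$$

Suppose $\mathfrak n\xi\ne0$. Property (5) passes to multiples of $\xi$, so we may assume that $\mathfrak n^2\xi=0$. In Čech notation for the parameters $x,y$, the class $\xi$ is then a combination of the socle element $[z/xy]$ and
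$$\xi_x=[z/x^2y],\qquad\xi_y=[z/xy^2],\qquad\xi_z=[1/xy].$$
These four classes have distinct weights, and the socle has the largest. Taking lowest-weight parts, we get (5) in $G$, with $h_e$ homogeneous and nonzero, for one of $\xi_x,\xi_y,\xi_z$.

In each case, the following table gives a multiple $\eta$ of some $F^j\xi$, up to a nonzero scalar, whose annihilator is a parameter ideal. The entries follow by substituting $z^2=-\varphi$.

| $p$ | type | $\eta$ | annihilator |
|---|---|---|---|
| 3, 5 | all | $\xi_z=[1/xy]$ | $(x,y)$ |
| 3 | all | $F\xi_x\sim[z/x^3y^3]$ | $(y^3,z)$ |
| 3 | $E_6$ | $F\xi_y\sim[z/x^3y^2]$ | $(y^2,z)$ |
| 3 | $E_7$ | $y^3z\,F^2\xi_y\sim[1/x^2y^3]$ | $(x^2,y^3)$ |
| 3 | $E_8$ | $F\xi_y\sim[z/x^3y]$ | $(y,z)$ |
| 5 | $E_8$ | $x^2F\xi_x\sim F\xi_y\sim[z/x^2y^5]$ | $(x^2,z)$ |

In every row, both parameters have weight at least $\frac43p^j$. Since $G$ is Gorenstein, a class with annihilator $(\alpha,\beta)$ is a unit times $[1/\alpha\beta]$. So the annihilator of $F^{e-j}\eta$ is $(\alpha^{q/p^j},\beta^{q/p^j})$.

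This ideal contains $h_e$, so $v(h_e)\ge\frac43q$. That contradicts (5) for large $e$, and Theorem B is proved. ∎
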